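# A short proof that trees are almost graceful

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adamaszek, Allen, Grosu and Hladký proved that every $n$-vertex tree of maximum degree $o(n/\log n)$ can be labelled injectively from $\{1,\dots,(1+o(1))n\}$ so that all edge differences are distinct. We give a short proof whose only outside tool is Azuma's inequality. In a separate section we use the same method to remove the degree condition.

## 1. Introduction

An *$N$-graceful labelling* of a tree $T$ is an injection $\psi:V(T)\to[N]=\{1,\dots,N\}$ for which the differences $|\psi(u)-\psi(v)|$, $uv\in E(T)$, are distinct. The Graceful Tree Conjecture of Rosa [7] says that every $n$-vertex tree has an $n$-graceful labelling. It is open. Adamaszek, Allen, Grosu and Hladký proved the following approximate version.

**Theorem 1** ([1]). *For every $\gamma>0$ there are $\eta>0$ and $n_0$ such that every tree with $n>n_0$ vertices and maximum degree at most $\eta n/\log n$ has a $\lceil(1+\gamma)n\rceil$-graceful labelling.*

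To our knowledge, the only previous proof is the one in the 40-page paper [1].

For arbitrary trees, Van Bussel [8] showed that $2n-1-\operatorname{diam}(T)$ labels suffice, and asked whether $(2-\varepsilon)n$ do. Letzter, Pokrovskiy and Williams [4] proved that every tree has a bijective labelling by $[n]$ with $(1-o(1))n$ distinct differences. Their result allows repeated differences, so it does not give Theorem 1. Both [1] and [4] pose the problem of removing the degree condition from Theorem 1. This problem and Van Bussel's question are still treated as open in [6].

**What is new.** Sections 2 and 3 give a short, complete proof of Theorem 1. Section 4, which is not needed for that proof, extends the method to all trees. This answers both questions for large $n$.

**Theorem 2.** *For every $\gamma>0$ there is $n_0$ such that every tree with $n>n_0$ vertices has a $\lceil(1+\gamma)n\rceil$-graceful labelling.*

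**Why the proof is simpler.** As in [1], we label the tree at random and show that the unused labels and differences stay quasirandom. In [1], errors in quasirandomness bias later choices, which creates further errors. Controlling this feedback requires a growing sequence of tolerances, two layers of estimates for conditional expectations, and the differential equation method.

We remove the feedback. Each round labels a whole subtree at a fresh random location. A short count shows that every label or difference is used in that round with probability *at most* a number $q$ fixed in advance. We then discard a few more at random, so that each is hit *exactly* $q$ times in expectation. Bias in the labelling now affects only which items are discarded. One tolerance and one martingale estimate suffice, and boundary effects need no separate treatment.

**Credit.** From [1] we take the ideas of cutting the tree into pieces, labelling each piece in a random pair of mirror-image intervals, and counting configurations with one or two edges. That paper also discards labels, but with fixed distributions that correct only boundary effects. Equalising survival probabilities by deliberate waste is a standard device in nibble arguments; see Alon, Kim and Spencer [2] and the "equalizing coin flips" of Molloy and Reed [5]. Section 4 borrows from [4] the idea of treating all vertices of high degree almost as a single vertex.

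## 2. Two elementary estimates

We use Azuma's inequality [3, Theorem 2.25]: if $Z_1,\dots,Z_m$ are martingale differences with $|Z_i|\le c_i$, then
$$\mathbb P\Big(\Big|\sum Z_i\Big|>t\Big)\le 2\exp\Big(-\frac{t^2}{2\sum c_i^2}\Big).$$
We write $x=y\pm\theta$ for $|x-y|\le\theta$.

**Lemma 3.** *Let $Y$ and $Z$ be independent nonnegative integer random variables, where $Z$ is a sum of independent indicators. Suppose that $\mathbb E(Y+Z)=Q=\rho_1+\dots+\rho_r$ with all $\rho_j\in[0,1]$. Then*
$$\Big|\mathbb P(Y+Z=0)-\prod_j(1-\rho_j)\Big|\le \mathbb E\binom Y2+\frac{Q^2}2 .$$

*Proof.* The product lies between $1-Q$ and $1-Q+Q^2/2$. For every integer $h\ge0$ we have $1-h\le \mathbf 1_{h=0}\le 1-h+\binom h2$. So the probability lies between $1-Q$ and $1-Q+\mathbb E\binom{Y+Z}2$. Finally,
$$\mathbb E\binom{Y+Z}2\le\mathbb E\binom Y2+\mathbb EY\,\mathbb EZ+\frac{(\mathbb EZ)^2}2\le \mathbb E\binom Y2+\frac{Q^2}2.\qquad\blacksquare$$

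**Lemma 4.** *Consider a random process with at most $n$ rounds, which may stop after any round depending on its history. Let $X_0$ be a constant and let $X_i$ be determined by the first $i$ rounds. Suppose there are constants $\lambda_i\in[0,1]$, $b_i$ and $e_i$ such that, whenever round $i$ is played, $D_i=X_i-\lambda_iX_{i-1}$ satisfies*
$$|D_i|\le b_i,\qquad \big|\mathbb E[D_i\mid\text{earlier rounds}]\big|\le e_i .$$
*If $\sum e_i\le\theta/2$, then with probability at least $1-2n\exp\big(-\theta^2/(32\sum b_i^2)\big)$, every round $j$ that is played ends with $X_j=\lambda_1\cdots\lambda_jX_0\pm\theta$.*

*Proof.* Put $D_i=0$ if round $i$ is not played. If round $j$ is played, then
$$X_j-\lambda_1\cdots\lambda_jX_0=\sum_{i\le j}\lambda_{i+1}\cdots\lambda_jD_i .$$
Subtracting from each $D_i$ its conditional mean changes the sum by at most $\theta/2$. What remains is a sum of martingale differences bounded by $2b_i$. Apply Azuma's inequality with $t=\theta/2$ and take a union bound over $j$. $\blacksquare$

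## 3. Proof of Theorem 1

We may assume $\gamma\le1$. Implicit constants depend only on $\gamma$. Put
$$N=\lceil(1+\gamma)n\rceil,\qquad \ell=2\lfloor\gamma n/4\rfloor,\qquad M=(1+\gamma/3)n .$$
Then $N-\ell\ge(1+\gamma/2)n$ and $1-n/M\ge\gamma/4$.

If the theorem failed for $\gamma$, there would be a sequence of counterexamples with $n\to\infty$ and maximum degree $\Delta=o(n/\log n)$. So it suffices to label all sufficiently large trees $T$ in any sequence with these two properties. Put
$$k=\Big\lfloor\sqrt{n/(\Delta\log n)}\Big\rfloor\to\infty,\qquad \theta=n/k^{1/3}=o(n).$$

### 3.1 Pieces

Root $T$. Repeatedly take a deepest vertex whose remaining subtree has at least $k$ vertices, and cut off that subtree as a *piece*. Anything left at the end is one more piece. Each piece has at most $k\Delta$ vertices.

List the pieces in reverse order of removal, and let their sizes be $s_1,\dots,s_m$. Then
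$$m=O(n/k),\qquad s_i\le\frac n{k\log n},\qquad \sum_i s_i^2\le\frac{n^2}{k\log n}.\tag{1}$$
The *top* of a piece is its vertex nearest the root. Each top other than the root has its parent in an earlier piece.

### 3.2 Resources and windows

The *resources* are the labels $1,\dots,N$ and the differences $0,\dots,N-1$, regarded as $2N$ distinct objects. A vertex with label $x$ whose parent has label $a$ *uses* the two resources
$$R(a,x)=\{\text{label }x,\ \text{difference }|a-x|\}.$$
Give the root an imaginary parent with label $1$, which itself uses nothing. It suffices to label $T$ so that no resource is used twice.

A *window* is a set $J$ of $\ell$ consecutive labels. Its *mirror* $\bar J=N+1-J$ is also a window. For a resource $z$, let $w(J,z)$ be the number of pairs $(x,y)\in J\times\bar J$ with $z\in R(x,y)$. Then $w(J,z)\le2\ell$, and for a uniformly random window $J$,
$$\mathbb E\,w(J,z)\le\frac{\ell^2}{N-\ell}.\tag{2}$$

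To prove (2), write $J=t+[\ell]$, $x=t+i$ and $y=N+1-t-j$, where $0\le t\le N-\ell$ and $i,j\in[\ell]$. If $z$ is a label, each pair $(i,j)$ gives $y=z$ for at most one $t$. If $z$ is a difference, we need $N+1-2t-i-j=\pm z$. Since $\ell$ is even, parity excludes half of the pairs $(i,j)$, and each other pair allows at most two values of $t$. In both cases $\sum_Jw(J,z)\le\ell^2$, which gives (2).

### 3.3 The invariant

For each label $a$, window $J$ and resource $z$, define two families of sets of resources. Members are counted with multiplicity.

- $\mathcal A(a,J)$ has one member $R(a,x)$ for each $x\in J$.
- $\mathcal B(a,J,z)$ has one member $\big(R(a,x)\cup R(x,y)\big)\setminus\{z\}$ for each $(x,y)\in J\times\bar J$ with $z\in R(x,y)$ and $R(a,x)\cap R(x,y)=\emptyset$.

The first family has $\ell$ members, each of size $2$. The second has at most $w(J,z)$ members, each of size $3$. There are $O(n^3)$ families in all.

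*Each resource lies in at most four members of any one family.* This is clear for $\mathcal A$. For $\mathcal B$ with $z$ a label, we have $y=z$, and the resource must be the label $x$ or one of the differences $|a-x|$, $|x-z|$. With $z$ a difference, we have $y\in\{x-z,x+z\}$, and the resource must be one of the labels $x,y$ or the difference $|a-x|$. In each case a given resource allows at most four pairs $(x,y)$.

Initially all resources are *free*. A member of a family is free if all its elements are. The state is *$p$-good* if each of our families $\mathcal F$ has $p^r|\mathcal F|\pm\theta$ free members, where $r$ is the size of its members. The initial state is $1$-good.

Put $C=30/\gamma^2$ and
$$p_i=1-\frac1M\sum_{j\le i}(s_j+C).$$
Since $m=o(n)$, we have $p_i\ge\gamma/4-o(1)\ge\gamma/5$ for all $i$. Round $i$ will label the $i$th piece. We play it only if the state is $p_{i-1}$-good, and otherwise we stop.

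### 3.4 One round

Fix the history before round $i$. All probabilities below are conditional on it, and "free" means free at the start of the round. Write
$$p=p_{i-1},\qquad s=s_i,\qquad q=\frac{s+C}{pM}=O(s/n),$$
so that $p_i=(1-q)p$.

**Labelling.** Choose a window $J$ uniformly at random. Assign $J$ to the vertices of the piece at even distance from its top, and $\bar J$ to the others. Label the vertices in a fixed order, parents before children. Each vertex chooses uniformly among the labels in its window for which the two resources it would use are free and not yet used in this round.

Each earlier vertex of the round rules out at most three labels. By goodness of the families $\mathcal A$, the number of choices is therefore always at least
$$d=p^2\ell-\theta-3s=(1-o(1))p^2\ell .$$
In particular, given all earlier choices, a vertex uses any given resource with probability at most $2/d$.

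**Claim.** *Each free resource $z$ is used in this round with probability $\mu_z\le q$.*

*Proof.* The top uses $z$ with probability at most $2/d$. This is at most $C/(pM)$, because $p\ge\gamma/5$, $M\le4n/3$ and $\ell\sim\gamma n/2$.

Let $v$ be any other vertex of the piece. Let $u$ be its parent and $J_u$ the window of $u$. Condition on $J$ and on all labels chosen before that of $u$. This fixes the label $a$ of the parent of $u$.

If $v$ uses $z$, then the labels $(x,y)$ of $(u,v)$ correspond to a free member of $\mathcal B(a,J_u,z)$. There are at most $p^3w(J_u,z)+\theta$ such pairs, whatever $a$ is, and each occurs with probability at most $1/d^2$. Since $J_u$ is a uniformly random window, (2) gives
$$\mathbb P(v\text{ uses }z)\le\frac{p^3\ell^2/(N-\ell)+\theta}{d^2}=\frac{1+o(1)}{p(N-\ell)}\le\frac1{pM}.\tag{3}$$
Summing over the piece proves the claim. $\blacksquare$

**Discarding.** Make $\lceil2Nq\rceil$ draws, independent of each other and of $J$ and the labels just chosen. Each draw returns the free resource $z$ with probability
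$$\frac{q-\mu_z}{\lceil2Nq\rceil},$$
and returns nothing with the remaining probability. These numbers are nonnegative by the Claim, and their sum is at most $1$.

At the end of the round, all resources that were used or drawn cease to be free. For each free resource, the expected number of uses plus draws is exactly $q$.

### 3.5 The state stays good

Fix a family $\mathcal F$ with members of size $r$, and let $X_i$ be its number of free members after round $i$. For a member $F$ that is free at the start of round $i$, let $Y_F$ count its elements used in that round, and let $Z_F$ count the draws landing in $F$. Then $\mathbb E(Y_F+Z_F)=rq$, and $F$ stays free exactly when $Y_F+Z_F=0$.

There are three ways in which two given elements of $F$ can both be used.

- Two different vertices use them. This has probability at most $s^2(2/d)^2$.
- One vertex other than the top uses both. This determines its label and leaves at most two possible labels for its parent, which is in the same piece. So it has probability at most $2s/d^2$.
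- The top uses both. In any outcome, this happens for at most four members $F$.

As $|\mathcal F|\le2\ell$, it follows that $\sum_F\mathbb E\binom{Y_F}2=O(s^2/n+1)$.

Put $D_i=X_i-(1-q)^rX_{i-1}$. Summing Lemma 3 over the free members gives
$$|\mathbb E D_i|=O(s^2/n+1+\ell q^2)=O(s^2/n+1).$$
Each resource lies in at most four members, so also
$$|D_i|\le4\big(2s+\lceil2Nq\rceil\big)+3q\cdot2\ell=O(s).$$

Apply Lemma 4 with $\lambda_i=(p_i/p_{i-1})^r$, $b_i=O(s_i)$ and $e_i=O(s_i^2/n+1)$. By (1),
$$\sum e_i=O(n/k)=o(\theta),\qquad \frac{\theta^2}{\sum b_i^2}=\Omega(k^{1/3}\log n).$$
So with probability $1-n^{-\omega(1)}$, every round $j$ that is played ends with $X_j=p_j^r|\mathcal F|\pm\theta$.

By a union bound over the $O(n^3)$ families, with probability $1-o(1)$ every round $j$ that is played ends in a $p_j$-good state. In that case all rounds are played, and $T$ is labelled with no resource used twice. This proves Theorem 1. $\blacksquare$

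## 4. Removing the degree condition

We now prove Theorem 2. The idea is to give very small labels to a small set of vertices that cuts the tree into small components. An edge from such a vertex to a label $x$ has difference close to $x$. We can therefore reserve labels and differences for these edges together, in short blocks.

Assume $\gamma\le1$ and $n$ large, and keep $N,\ell,M$ and the windows from Section 3. Now put
$$K=\lceil n^{1/10}\rceil,\qquad H=6K^2,\qquad L=K^3,\qquad\theta=n^{0.96}.$$
The *blocks* are the intervals $\{jL,\dots,(j+1)L-1\}$, $j\ge0$, that meet $[N]$. A label $x$ is *high* if $x\ge L$ and $(x\bmod L)\ge H$. If $x$ is high and $h\in[H]$, then $x-h$ lies in the same block as $x$.

### 4.1 Hubs

Root $T$. Repeatedly take a deepest vertex whose remaining subtree has more than $n/K$ vertices, put that vertex in a set $S$, and delete the subtree. This happens fewer than $K$ times. Add the root to $S$.

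Next, while some vertex of $T$ outside $S$ has two neighbours in $S$, add it to $S$. Each such addition reduces the number of components of $T[S]$, so in the end $|S|\le2K$.

Call the vertices of $S$ *hubs*. Each component of $T-S$ has at most $n/K$ vertices. In this section, a *top* is the vertex of such a component nearest the root. The parent of a top is a hub, so none of its children is a hub.

**Proposition 5.** *The forest $T-S$ has an injective labelling by high labels in $[N]$, with distinct edge differences, such that:*

*(a) no edge difference is divisible by $K$;*

*(b) a block containing the label of a top $v$ contains no edge difference, and every label used in it belongs to a top with the same parent as $v$.*

*Proof of Theorem 2 from Proposition 5.* Label the hubs from $[H]$ in order of depth, giving the root label $1$. If a hub's parent has label $a$, choose its label $x\equiv a\pmod K$ so that $R(a,x)$ avoids the resources used by earlier hubs. There are $6K$ candidates, and each of the fewer than $2K$ earlier hubs excludes at most three. So a choice exists, and the resulting labelling of $T$ is injective.

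An edge from a hub down to a top has its difference in the block of that top's label. By (b), these differences are distinct from each other and from those in $T-S$.

The remaining edges lead down to hubs. Their differences are distinct multiples of $K$, so by (a) they differ from those in $T-S$. Each lies either in the first block or in the block of the label of a non-top vertex of $T-S$. Neither kind of block contains the label of a top. Hence all differences are distinct. $\blacksquare$

### 4.2 Proof of Proposition 5

**Bundles.** For each hub, group the components whose tops are its children into *bundles*. Fill one bundle at a time, closing it once it has $L-H$ components or at least $n/K$ vertices.

Suppose there are $m$ bundles in all, the $i$th having $s_i\le2n/K$ vertices and $\tau_i$ tops. Put $\tau=\sum\tau_i$. Then $m\le\tau/(L-H)+3K$, so
$$mL\le\tau+o(n),\qquad\sum_i(s_i+L)^2=O(n^{1.9}).\tag{4}$$

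**Resources and families.** Treat the blocks as a third kind of resource. A top with label $x$ now uses only
$$R(*,x)=\{\text{the block containing }x\},$$
and the tops of one bundle will share their block.

Define $\mathcal A(a,J)$ and $\mathcal B(a,J,z)$ as in Section 3.3, for $a\in\{*\}\cup\{L,\dots,N\}$ and $z$ a label or difference. This time keep only the members whose elements lie in distinct blocks, where a block lies in itself.

For $a\ge L$, the numbers $x$ and $|a-x|$ share a block only if $|2x-a|<L$. Hence $|\mathcal A(a,J)|\ge\ell-L$. In any one family, a label or difference belongs to at most four members, and a block belongs to at most $2L$.

**The invariant.** The target densities will be $\beta_i$ for blocks and $p_i$ for labels and differences, where
$$\beta_i=\frac\gamma{10}+\frac{\tau-iL}M,\qquad p_i=1-\beta_0-\frac1M\sum_{j\le i}(s_j-\tau_j).$$
By (4) and $1-n/M\ge\gamma/4$, all these numbers lie in $[\gamma/11,1]$.

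Let $\pi_i(\mathcal F)$ be the product of the target densities over a member of $\mathcal F$. For $\mathcal A$ and $\mathcal B$ respectively, this is $p_i^2$ and $p_i^3$ when $a\ne*$, and $\beta_i$ and $\beta_ip_i$ when $a=*$. The state after round $i$ is *good* if every family has $\pi_i(\mathcal F)|\mathcal F|\pm2\theta$ free members. As before, we stop if the state is not good.

**The initial state.** Mark each block independently with probability $\beta_0$. The initially free resources are the marked blocks, and the labels and differences lying in unmarked blocks.

The elements of a member lie in distinct blocks, so $\mathcal F$ has $\pi_0(\mathcal F)|\mathcal F|$ free members in expectation. Each of the $O(n/L)$ marks affects this count by $O(L)$. Revealing the marks one at a time, Azuma's inequality bounds the probability of a deviation greater than $\theta$ by $2\exp(-\Omega(\theta^2/(nL)))$. So we may fix a marking in which every family deviates by at most $\theta$.

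**Round $i$.** Write $p=p_{i-1}$, $\beta=\beta_{i-1}$, $s=s_i$, and
$$q=\frac{s-\tau_i}{pM},\qquad q'=\frac L{\beta M}.$$
Then $p_i=(1-q)p$ and $\beta_i=(1-q')\beta$.

Choose a uniformly random window $J$, and then a uniformly random free block contained in $J$. This is not the first block, since $0\notin J$, so it has $L-H$ high labels. Label the tops of the $i$th bundle by a uniformly random injection into these labels.

By goodness of $\mathcal A(*,J)$, there are at least $(\beta\ell-2\theta)/L-2=(1-o(1))\beta\ell/L$ blocks to choose from. Thus, given $J$, a top receives any given label with probability at most $(1+o(1))/(\beta\ell)$. A block lies in at most $\ell$ windows, so it is used with probability at most
$$\frac\ell{N-\ell}\cdot\frac{(1+o(1))L}{\beta\ell}\le q'.$$

Label the other vertices of the bundle as in Section 3.4, using $J$ at even distance from the top of their component and $\bar J$ at odd distance. Impose three extra rules on each such vertex:

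- its label is high;
- its difference is not divisible by $K$;
- its resources and those used by its parent all lie in distinct blocks.

These rules exclude $O(nH/L+n/K+L)=o(n)$ labels. So the number of choices is still always at least some $d=(1-o(1))p^2\ell$.

Let $z$ be a free label or difference, and let $v$ be a non-top vertex of the bundle, with parent $u$. If $v$ uses $z$, the third rule ensures that the labels of $u$ and $v$ correspond to a member that we kept in the relevant family $\mathcal B$. If $u$ is not a top, the proof of (3) therefore applies, with $2\theta$ in place of $\theta$. If $u$ is a top, condition only on $J$ and use $\mathcal B(*,J,z)$. Averaging over $J$ gives
$$\mathbb P(v\text{ uses }z)\le(1+o(1))\frac{\beta p\,\ell^2/(N-\ell)+2\theta}{\beta\ell\cdot d}=\frac{1+o(1)}{p(N-\ell)}\le\frac1{pM}.$$
Hence $z$ is used with probability at most $q$.

Now discard as in Section 3.4. Use $\lceil2Nq\rceil=O(s)$ draws to bring the expected number of uses plus draws of each free label and difference to exactly $q$. There are at most $2N/L$ blocks, so a further $\lceil2Nq'/L\rceil=O(1)$ independent draws bring that of each free block to exactly $q'$.

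**Concentration.** Two given labels or differences are both used with probability $O(s^2/n^2)$. Indeed, only the first two cases of Section 3.5 now arise, and every vertex of the bundle receives any given label with probability $O(1/n)$. A given block and a given label or difference are both used with probability at most $q'\cdot2s/d=O(Ls/n^2)$. No member contains two blocks.

Fix a family $\mathcal F$. Let $X_i$ count its free members after round $i$, and put
$$\lambda_i=\pi_i(\mathcal F)/\pi_{i-1}(\mathcal F),\qquad D_i=X_i-\lambda_iX_{i-1}.$$
Apply Lemma 3 to each free member, taking $\rho_j=q$ for labels and differences and $\rho_j=q'$ for a block. Since $|\mathcal F|\le2\ell$, this gives
$$\big|\mathbb E[D_i\mid\text{earlier rounds}]\big|=O\big((s+L)^2/n\big).$$
The round removes $O(s)$ labels and differences and $O(1)$ blocks, and $1-\lambda_i=O((s+L)/n)$. Hence $|D_i|=O(s+L)$.

By (4), Lemma 4 applies with $\sum e_i=O(n^{0.9})=o(\theta)$ and $\theta^2/\sum b_i^2=\Omega(n^{0.02})$. Take a union bound over the $O(n^3)$ families. With probability $1-o(1)$, every round $j$ that is played ends with
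$$X_j=\frac{\pi_j(\mathcal F)}{\pi_0(\mathcal F)}X_0\pm\theta=\pi_j(\mathcal F)|\mathcal F|\pm2\theta$$
for every family. In that case all rounds are played.

The tops then have distinct labels in marked blocks, and each marked block serves at most one bundle. All other labels and all edge differences lie in unmarked blocks, and none is used twice. This gives injectivity, distinct differences and (b). All labels are high by construction, and the second extra rule gives (a). This proves Proposition 5, and hence Theorem 2. $\blacksquare$

## References

[1] A. Adamaszek, P. Allen, C. Grosu and J. Hladký, Almost all trees are almost graceful, *Random Structures & Algorithms* 56 (2020), 948–987. arXiv:1608.01577.

[2] N. Alon, J. H. Kim and J. Spencer, Nearly perfect matchings in regular simple hypergraphs, *Israel Journal of Mathematics* 100 (1997), 171–187.

[3] S. Janson, T. Łuczak and A. Ruciński, *Random Graphs*, Wiley, 2000.

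[4] S. Letzter, A. Pokrovskiy and E. Williams, On the gracesize of trees, arXiv:2511.11331 (2025).

[5] M. Molloy and B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.

[6] O. Okechukwu, Graceful supertrees with at most $2m-\operatorname{diam}(T)$ edges, arXiv:2611.01340 (2026).

[7] A. Rosa, On certain valuations of the vertices of a graph, in *Theory of Graphs (International Symposium, Rome, 1966)*, Gordon and Breach, 1967, 349–355.

[8] F. Van Bussel, Relaxed graceful labellings of trees, *Electronic Journal of Combinatorics* 9 (2002), R4.
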